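\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\chr}{\mathbf{1}}

\title[Riesz transforms on amenable groups]{Riesz transforms on amenable groups and operator-valued multipliers with obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Riesz transform, Cayley graph, covering manifold, wreath product, operator-valued multiplier}
\subjclass[2020]{42B20, 43A15, 58J35, 60B15}

\begin{document}

\begin{abstract}
We show that the Riesz transform can be unbounded on $L^p$ for every $p>2$ on a Cayley graph, and on the universal cover of a closed manifold. For wreath products we determine the range $p>2$ completely, for all generating sets. We also give a metabelian group on which the Riesz transform is bounded for some $p>2$ but for no $p>6$. The proofs treat the Riesz transform as an operator-valued multiplier, whose symbol involves Schr\"odinger operators with obstacles.
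\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an infinite, finitely generated group. Call a probability measure $\mu$ on $G$ \emph{admissible} if it is symmetric and its support is a finite generating set. For such a measure, put
\[
\nabla_s f(g)=f(gs)-f(g),\qquad \nabla f=\big(\sqrt{\mu(s)/2}\,\nabla_s f\big)_{s},\qquad \Delta=\nabla^*\nabla=-\sum_s\mu(s)\nabla_s .
\]
The Riesz transform $\nabla\Delta^{-1/2}$ is an isometry on $\ell^2(G)$. We say that $(R_p)$ holds if it extends boundedly to $\ell^p(G)$, and we use the same terminology on complete Riemannian manifolds. The exponents $p\ge2$ for which $(R_p)$ holds form an interval, whose right endpoint we denote by $p_*(G,\mu)$.

If $G$ is not amenable, then $\Delta^{-1/2}$ is itself bounded on $\ell^p$ for $1<p<\infty$, by Kesten's theorem and interpolation, so $p_*=\infty$. If $G$ has polynomial growth, then $p_*=\infty$ by a theorem of Alexopoulos \cite{A02}. The same is true on the corresponding normal coverings of closed manifolds \cite{ACDH04,D04}. This leaves the question whether $(R_p)$ holds for $p>2$ on every Cayley graph, and on every normal covering of a closed manifold. We answer it in the negative. For wreath products the answer is the following dichotomy.

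\begin{theorem}\label{thm:wreath}
Let $L$ and $B$ be finitely generated groups, with $L$ nontrivial and $B$ infinite. Let $\mu$ be any admissible measure on $G=L\wr B$.
\begin{enumerate}
\item[(i)] If $G$ is not amenable, or if $L$ is finite and $B$ is virtually cyclic, then $(R_p)$ holds for all $p\in(2,\infty)$.
\item[(ii)] In all other cases, $(R_p)$ fails for every $p>2$.
\end{enumerate}
\end{theorem}

Thus $p_*=\infty$ on $\ZZ_2\wr\ZZ$, while $p_*=2$ on $\ZZ_2\wr\ZZ^2$ and on $\ZZ\wr\ZZ$. The failure passes to manifolds. It also occurs for the metabelian group
\begin{equation}\label{eq:baumslag}
\big(\ZZ[X_1^{\pm1},X_2^{\pm1}]/(1+X_1-X_2)\big)\rtimes\ZZ^2,
\end{equation}
which Baumslag \cite{B72} proved to be finitely presented.

\begin{theorem}\label{thm:cover}
Let $G$ be a group as in Theorem \ref{thm:wreath}(ii), or the group \eqref{eq:baumslag}, and let $p>2$. Then $(R_p)$ fails for every admissible measure on $G$, and on every connected normal Riemannian covering of a closed manifold with deck group $G$.
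\end{theorem}

Every finitely presented group is the fundamental group of a closed $4$-manifold. Hence there is a closed $4$-manifold such that, for every metric on it, $(R_p)$ fails on the universal cover for all $p>2$. Since the surface group of genus two maps onto $\ZZ\wr\ZZ$, the same failure occurs on a normal covering of a closed hyperbolic surface.

The values $2$ and $\infty$ are not the only possible ones.

\begin{theorem}\label{thm:inter}
Let $\cM=\FF_2[X_1^{\pm1},X_2^{\pm1},X_3^{\pm1}]/(1+X_1+X_2+X_3)$ and $G=\cM\rtimes\ZZ^3$. Let $\mu$ be uniform on the seven elements $(1,0)$ and $(0,\pm e_i)$, $i=1,2,3$. Then $2<p_*(G,\mu)\le6$.
\end{theorem}

The range $1<p\le2$ is of a different nature: there $(R_p)$ holds on every complete manifold, as recently proved by Chen, Jiang, Li and Li \cite{CJLL26}. For $p>2$, sufficient conditions in terms of the heat semigroup are given in \cite{ACDH04,CDLY26}. The familiar counterexamples are connected sums \cite{CD99}, cones \cite{Li99} and fractal-like spaces \cite{CCFR17}, none of which has a cocompact group of isometries. Positive results with exponential growth and no spectral gap are known for $ax+b$ groups \cite{M23}, Damek--Ricci spaces \cite{LM26} and flow Laplacians on trees \cite{MSTV25}. All of these are nonunimodular settings. We know of no amenable Cayley graph of superpolynomial growth on which $(R_p)$ had been decided for any $p>2$.

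Our starting point is the idea of Liu and Martini \cite{LM26}, which develops that of \cite{M23}. They regard an invariant operator on a semidirect product $N\rtimes\RR_+$ as a function of commuting self-adjoint operators on $N$, with values in operators on $L^2(\RR_+)$. The symbol of the Laplacian is then a Schr\"odinger operator, and estimates for the symbol are assembled by Littlewood--Paley theory.

On $L\wr B$ we take as commuting operators the averages over individual lamps. A point of their joint spectrum is a subset $S$ of $B$, and the symbol of $\Delta$ is a Laplacian on $B$ with obstacles on $S$. This correspondence is familiar from the spectral theory of lamplighter groups \cite{LNW08}. The three theorems reflect the geometry of the obstacles:
\begin{itemize}
\item on a line, they cut the space into intervals, which is harmless;
\item in a larger base they can be thin, and for infinite $L$ they can be arbitrarily weak, which destroys $(R_p)$, much as a Dirichlet obstacle does in Euclidean space \cite{KVZ16};
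\item in Theorem \ref{thm:inter} they always have large capacity, but their complement can have a re-entrant edge.
\end{itemize}
Our symbols have no smoothness in $S$, so the multiplier theorem of \cite{LM26} does not apply. We replace it by a martingale argument in Section \ref{s:lamp}, and by a square function argument in Section \ref{s:inter}.

Several other ideas are borrowed. The inequality in Lemma \ref{lem:K} is derived as in Ledoux's proof of Buser's inequality \cite{L94}, and its use resembles the comparison between speed and $L^q$ compression in \cite{NP08}. The choice of a vector with small spectrum in Section \ref{ss:wreath} follows \cite{LP13}, and the summable sequence in Section \ref{ss:baumslag} is a homoclinic point as in \cite{LSV13}. The filtration in Section \ref{s:lamp} is modelled on the Calder\'on--Zygmund sets of \cite{H18,HS03}. Trading an exponential gain on $L^2$ against a polynomial loss at an endpoint is a standard device, see \cite{S88}.

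We do not determine the exact value of $p_*$ in Theorem \ref{thm:inter}, nor whether $p_*(G,\mu)$ can depend on $\mu$.

\subsection*{Notation}
We write $\|\cdot\|_{p\to p}$ for operator norms on $\ell^p$, and $q=p/(p-1)$. Constants implicit in $\lesssim$ and $\simeq$ may depend on the group, the measures and the exponents, but never on scales or on obstacle sets.

\section{Preliminaries}

The group $L\wr B$ consists of the pairs $(\omega,b)$, where $b\in B$ is the \emph{position} and $\omega:B\to L$ is a finitely supported configuration of \emph{lamps}. The product is $(\omega,b)(\omega',b')=(\omega\,\omega'(b^{-1}\cdot),bb')$. In $\cM\rtimes\ZZ^d$, the product is $(m,x)(m',x')=(m+X^xm',x+x')$.

For $R>0$ let $\cG_R=(1+R^2\Delta)^{-1}$. If $(Z_n)$ is the $\mu$-random walk from $e$, then
\begin{equation}\label{eq:geom}
\cG_Rf(g)=\EE f(gZ_T),\qquad \PP(T\ge n)=\big(R^2/(1+R^2)\big)^n,
\end{equation}
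with $T$ independent of the walk. For $1\le p\le\infty$ we have
\begin{equation}\label{eq:basic}
\|\cG_R\|_{p\to p}\le1,\qquad \|\Delta\cG_R\|_{p\to p}\le2R^{-2},\qquad \|\nabla\cG_R\|_{2\to2}\le R^{-1}.
\end{equation}
Put
\[
\Psi_R=\cG_R-\cG_R^2,\qquad \Theta_j=\int_{2^j}^{2^{j+1}}\cG_R\Psi_R\,dR\quad(j\ge0).
\]
Below, a sum over $k$ involving $\Theta_{k+m}$ runs over an arbitrary finite set of integers $k\ge\max\{0,-m\}$. All bounds are uniform in that set.

\begin{lemma}\label{lem:red}
\begin{enumerate}
\item[(i)] If $\sup_N\|\nabla\sum_{j=0}^N\Theta_j\|_{p\to p}<\infty$, then $(R_p)$ holds.
\item[(ii)] Let $Y_k$ be operators such that $\|\sum_kY_kf_k\|_2^2\lesssim\sum_k\|Y_kf_k\|_2^2$ for all $f_k$. Let $m\in\ZZ$, and suppose that $\|Y_k\cG_R\|_{2\to2}\le\varepsilon/R$ whenever $2^{k+m}\le R\le2^{k+m+1}$. Then $\|\sum_kY_k\Theta_{k+m}\|_{2\to2}\lesssim\varepsilon$.
\end{enumerate}
\end{lemma}
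\begin{proof}
By the spectral theorem, $\int_0^\infty\nabla\cG_R\Psi_R\,dR=\frac{\pi}{16}\nabla\Delta^{-1/2}$ strongly on $\ell^2$. The part $R\le1$ is bounded on $\ell^p$, so (i) follows from Fatou's lemma. Part (ii) follows from the Cauchy--Schwarz inequality and $\int_0^\infty\|\Psi_Rf\|_2^2\,dR/R\simeq\|f\|_2^2$.
\end{proof}

We shall also use the following martingale inequality. Let $A_0,A_1,\dots$ be the conditional expectations for increasingly coarse partitions of a countable set into finite subsets. Let $d_k$ be finitely many functions, with $d_k$ in the range of $A_k-A_{k+1}$. Then, for $2<p<\infty$,
\begin{equation}\label{eq:garsia}
\Big\|\sum_kd_k\Big\|_p\lesssim_p\Big\|\sup_n\Big(A_n\sum_{k\le n}|d_k|^2\Big)^{1/2}\Big\|_p .
\end{equation}
This is Burkholder's inequality combined with Garsia's lemma on increasing processes \cite{G73}. No regularity of the partitions is required.

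\section{Unboundedness for \texorpdfstring{$p>2$}{p>2}}

\subsection{An obstruction}
For an admissible measure on $G$, define
\begin{equation}\label{eq:Kdef}
K(R,f)=\min_{v}\big(\|f-v\|_2^2+R^2\|\nabla v\|_2^2\big)=\langle f-\cG_Rf,f\rangle=R^2\langle\nabla\cG_Rf,\nabla f\rangle .
\end{equation}

\begin{lemma}\label{lem:K}
Let $p>2$. Assume that $(R_p)$ holds for some admissible measure on $G$, or on some covering with deck group $G$ as in Theorem \ref{thm:cover}. Then, for every admissible measure on $G$ and all finitely supported $f$,
\begin{equation}\label{eq:K}
K(R,f)\lesssim R\,\|\nabla f\|_q\|f\|_p .
\end{equation}
\end{lemma}
\begin{proof}
The moment inequality for generators of contraction semigroups shows that $(R_p)$ implies
\begin{equation}\label{eq:moment}
\|\nabla u\|_p\lesssim R^{-1}\|u\|_p+R\|\Delta u\|_p\qquad(R>0).
\end{equation}
Hence $\|\nabla\cG_R\|_{p\to p}\lesssim R^{-1}$. By the last expression in \eqref{eq:Kdef}, the inequality \eqref{eq:K} holds on the graph or manifold where $(R_p)$ is assumed. By the first expression, it is insensitive to a change of admissible measure.

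It remains to pass from a covering $M$ to $G$. Choose $0\le\chi\in C_c^\infty(M)$ with $\sum_g\chi(g^{-1}\cdot)=1$ and $\chi=1$ on a small ball $U$. Then $\tilde f=\sum_gf(g)\chi(g^{-1}\cdot)$ satisfies $\|\tilde f\|_p\lesssim\|f\|_p$ and $\|\nabla\tilde f\|_q\lesssim\|\nabla f\|_q$. Given $\tilde v\in H^1(M)$, let $v(g)$ be its mean over $gU$. Then $\|f-v\|_2\lesssim\|\tilde f-\tilde v\|_2$. Moreover $\|\nabla v\|_2\lesssim\|\nabla\tilde v\|_2$, by the Poincar\'e inequality on the translates of a fixed large smooth domain. So $K(R,f)\lesssim K(R,\tilde f)$.
\end{proof}

A \emph{random phase} on $G$ is a random function $F$ from $G$ to the unit circle such that $F(e)=1$ and $F(g\,\cdot)/F(g)$ has the law of $F$ for every $g\in G$.

\begin{proposition}\label{prp:phase}
Let $G$ be amenable and assume \eqref{eq:K}. Let $Z_T$ be as in \eqref{eq:geom}. Then, uniformly over $R$ and over all random phases $F$ independent of $Z_T$,
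\begin{equation}\label{eq:phase}
1-\EE F(Z_T)\lesssim R\max_{s\in\operatorname{supp}\mu}\big(\EE|F(s)-1|^q\big)^{1/q}.
\end{equation}
\end{proposition}
\begin{proof}
Apply \eqref{eq:K} to $f=F\chr_\Omega$, where $\Omega$ runs through a right F{\o}lner sequence. We have $\|f\|_p=|\Omega|^{1/p}$ and
\begin{align*}
\EE K(R,f)&=|\Omega|-\sum_h\PP(Z_T=h)\,|\Omega\cap\Omega h^{-1}|\,\EE F(h),\\
\EE\|\nabla f\|_q^q&\lesssim|\Omega|\max_s\EE|F(s)-1|^q+o(|\Omega|).
\end{align*}
Take expectations in \eqref{eq:K}, divide by $|\Omega|$, and pass to the limit.
\end{proof}

To prove Theorems \ref{thm:wreath}(ii) and \ref{thm:cover}, it now suffices to contradict \eqref{eq:phase}, for every $q<2$, with one convenient measure.

\subsection{Wreath products}\label{ss:wreath}
Let $G=L\wr B$ be amenable. Fix admissible measures $\nu$ on $L$ and $\beta$ on $B$, each with mass $1/2$ at the identity. Call $\delta\in(0,1]$ \emph{available} if there is a random phase $\zeta$ on $L$ such that $\varphi=\EE\zeta$ takes values in $[0,1]$ and
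\begin{equation}\label{eq:avail}
\max_{s\in\operatorname{supp}\nu}\EE|\zeta(s)-1|^2\lesssim\delta^2,\qquad \sum_{h\in L}\nu^{*n}(h)(1-\varphi(h))\gtrsim\min\{1,\delta^2n\}\quad(n\ge0),
\end{equation}
with constants depending only on $\nu$.

\begin{lemma}
The value $\delta=1$ is available. If $L$ is infinite, arbitrarily small values are available.
\end{lemma}
\begin{proof}
For $\delta=1$, take $\zeta(h)=\xi_h/\xi_e$, with the $\xi_h$ independent and uniform on the circle. Then $\varphi=\chr_{\{e\}}$, and $\nu^{*n}(e)\le1/2$ for $n\ge1$.

If $L$ is infinite, then $0$ lies in the spectrum of its Laplacian, by amenability, but is not an eigenvalue. So, for arbitrarily small $\delta$, there is a real unit vector $v\in\ell^2(L)$ with spectral support in $[\delta^2/2,2\delta^2]$. The function $\gamma(h)=\langle v(\cdot\,h),v\rangle$ is positive definite, and $\sum_h\nu^{*n}(h)(1-\gamma(h))\simeq\min\{1,\delta^2n\}$. Let $\xi$ be the centred stationary Gaussian process on $L$ with covariance $\gamma$, and put $\zeta(h)=e^{i(\xi(h)-\xi(e))}$. Then $1-\varphi=1-e^{-(1-\gamma)}\simeq1-\gamma$, and \eqref{eq:avail} follows.
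\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wreath}(ii), and of Theorem \ref{thm:cover} for wreath products]
We use the measure $\mu=\nu*\beta*\nu$, where $\nu$ acts on the lamp at the identity. Let $\delta$ be available. Let $S\subset B$ contain each point independently with probability $\varepsilon$, and let $\zeta_b$, $b\in B$, be independent copies of $\zeta$. Then
\[
F(\omega,b')=\prod_{b\in S}\zeta_b(\omega(b))
\]
is a random phase on $G$. Since $q\le2$, the maximum in \eqref{eq:phase} is $O(\varepsilon^{1/q}\delta)$.

Take $R^2=n$ an integer. Let $(b_i)$ be the walk of positions, and $N_b=\#\{i<n:b_i=b\}$. Given $T$ and $(b_i)$, the lamps of $Z_T$ are independent. If $T\ge n$, the lamp at $b$ has made at least $N_b$ steps of the $\nu$-walk. Since $\PP(T\ge n)\gtrsim1$, we get from \eqref{eq:avail} that
\[
1-\EE F(Z_T)\gtrsim\EE\min\Big\{1,\ \varepsilon\sum_b\min\{1,\delta^2N_b\}\Big\}.
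\]
By the Cauchy--Schwarz inequality,
\[
\sum_b\min\{1,\delta^2N_b\}\ge\sum_{b:N_b>0}\frac{\delta^2N_b^2}{N_b+\delta^2N_b^2}\ge\frac{\delta^2n^2}{n+\delta^2\sum_bN_b^2}.
\]
Moreover $\EE\sum_bN_b^2\le2n\Gamma_n$, where $\Gamma_n=\sum_{j<n}\beta^{*j}(e)$. So $\sum_bN_b^2\le4n\Gamma_n$ with probability at least $1/2$. Choose $\varepsilon=(1+\delta^2\Gamma_n)/(\delta^2n)$. Whenever this number is at most $1$, the inequality \eqref{eq:phase} gives $1\lesssim\sqrt n\,\delta\,\varepsilon^{1/q}$, that is,
\begin{equation}\label{eq:contra}
(\delta^2n)^{1/q-1/2}\lesssim(1+\delta^2\Gamma_n)^{1/q}.
\end{equation}

If $B$ is not virtually cyclic, it has at least quadratic growth, so $\beta^{*j}(e)\lesssim1/j$ by Varopoulos' theorem (see \cite{W00}). Then $\Gamma_n\lesssim\log n$, and \eqref{eq:contra} with $\delta=1$ is false for large $n$.

If $L$ is infinite, fix $N\ge2$, take $n=\lceil N/\delta^2\rceil$, and let $\delta\to0$. As $B$ is infinite, $\Gamma_n=o(n)$. So \eqref{eq:contra} gives $N^{1/q-1/2}\lesssim1$, which is false for large $N$.
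\end{proof}

\subsection{Baumslag's group}\label{ss:baumslag}

\begin{proof}[Proof of Theorem \ref{thm:cover} for the group \eqref{eq:baumslag}]
Identify Laurent polynomials with finitely supported functions on $\ZZ^2$. Put $P_0=1+X_1-X_2$ and $P_1=(1+X_1+X_1^2)^4$. On the torus $|X_1|=|X_2|=1$, the polynomial $P_0$ has two zeros, with $X_1=e^{\pm2\pi i/3}$, and $|P_0|$ is comparable to the distance from them. So $P_1/P_0$ is of class $C^2$ there. Its Fourier coefficients form a real sequence $w\in\ell^1(\ZZ^2)$ with $P_0*w=P_1$. If $w$ were integer-valued, it would be finitely supported, and $P_0$ would divide $P_1$. Hence $w(y_0)\notin\ZZ$ for some $y_0$.

Let $w_N$ be the periodization of $w$ on $(\ZZ/N)^2$, and let $y$ be uniform in $(\ZZ/N)^2$. Since $P_0*w_N$ is integer-valued,
\[
F(m,x)=\exp\big(2\pi i\,(m*w_N)(y)\big)
\]
is well defined on the group, and it is a random phase. Let $\mu$ be uniform on $(\pm1,0)$, $(0,\pm e_1)$, $(0,\pm e_2)$. Since $w\in\ell^1$, the maximum in \eqref{eq:phase} is $O(N^{-2/q})$.

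On functions of the form $F(m,x)h(y-x)$, the Laplacian acts on $h$ as
\[
H=\Delta_0+\tfrac13(1-\cos2\pi w_N),
\]
where $\Delta_0$ is a multiple of the Laplacian of $(\ZZ/N)^2$. For large $N$, the potential at $y_0$ is bounded below. Effective resistances in $(\ZZ/N)^2$ are $O(\log N)$, so $\|h\|_\infty^2\lesssim\log N\,\langle Hh,h\rangle$. Hence $H\gtrsim(N^2\log N)^{-1}$. For $R^2=N^2\log N$, the number
\[
\EE F(Z_T)=N^{-2}\langle(1+R^2H)^{-1}1,1\rangle
\]
is therefore bounded away from $1$. Now \eqref{eq:phase} gives $1\lesssim N^{1-2/q}\sqrt{\log N}$, which is false for $q<2$.
\end{proof}

\section{Boundedness on lamplighter groups}\label{s:lamp}

In this section $L$ is finite, $B$ is infinite and virtually cyclic, and $\mu$ is any admissible measure on $G=L\wr B$.

\subsection{Reduction to one derivative}
Fix $z\in B$ generating a subgroup of finite index, and a finite set $V$ with $B=\bigsqcup_{v\in V}\langle z\rangle v$. We call $z^xV$ the \emph{block} $x$. We write points of $G$ also as $(\omega,x,v)$, where $b=z^xv$, and we write $u(x)$ for the slice $u(\cdot,x,\cdot)$.

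For finite $J\subset\ZZ$, let $E_J$ be the average over all values of the lamps in the blocks of $J$. This is an average of left translations. So the $E_J$ are commuting orthogonal projections, and they commute with $\Delta$. They also commute with
\[
\partial u(x)=u(x+1)-u(x)
\]
and with the Laplacian $\Delta_B$ of the projection of $\mu$ to $B$, which acts on the position only.

Fix an integer $a\ge4$ such that a step of the $\mu$-walk moves by at most $a$ blocks, and alters only lamps within $a$ blocks of both its initial and its final position. For integers $r\ge1$, put
\[
W_ru(x)=\chr_{r\ZZ}(x)\,(1-E_{[x-ar,x+ar]})u(x).
\]

\begin{lemma}\label{lem:base}
Let $1\le p\le\infty$.
\begin{enumerate}
\item[(i)] $\|(\Delta_B-\Delta)u\|_p\le2\|W_1u\|_p$, and $E_J(\Delta_B-\Delta)u(x)=0$ if $[x-a,x+a]\subset J$.
\item[(ii)] $\|\nabla u\|_p\lesssim\|\partial u\|_p+\|W_1u\|_p+\|\Delta u\|_p$.
\item[(iii)] $\partial^2u=\kappa*\Delta_Bu$, with convolution in $x$, for a matrix-valued kernel $\kappa$ that decays exponentially.
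\end{enumerate}
\end{lemma}
\begin{proof}
Let $s=(\omega_s,b_s)\in\operatorname{supp}\mu$. The difference $u((\omega,b)s)-u(\omega,bb_s)$ is unchanged if $u$ is replaced by $W_1u$. It vanishes if $u$ does not depend on the lamps within $a$ blocks of $b$. This proves (i), and reduces (ii) to
\[
\|\nabla_Bu\|_p\lesssim\|\partial u\|_p+\|\Delta_Bu\|_p,
\]
where $\nabla_B$ is the gradient in the position. Up to errors $O(\|\partial u\|_p)$, the operators $\nabla_B$ and $\Delta_B$ agree with the gradient and the Laplacian of the finite connected graph $\langle z\rangle\backslash B$, acting on $v$. These have the same kernel, and (ii) follows.

The Fourier transform in $x$ turns $\Delta_B$ into a Hermitian matrix $\hat\Delta_B(\theta)$ of trigonometric polynomials. The points $b$ and $zb$ are at bounded distance, so $\|\partial u\|_2\lesssim\|\nabla_Bu\|_2$. Hence $\hat\Delta_B(\theta)\gtrsim|e^{i\theta}-1|^2$. The rational function $(e^{i\theta}-1)^2\hat\Delta_B(\theta)^{-1}$ is thus bounded, hence analytic, on the circle. This proves (iii).
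\end{proof}

\subsection{Estimates for the symbol of the resolvent}
Let $\Lambda$ be the finite subgroup of lamp configurations supported in $V^{-1}V$. Choose a power $Q$ of $1-\Delta/2$ whose step distribution charges every element of $\Lambda$. For some $\eta>0$, a step of the $Q$-walk can then be realized as follows. With probability $\eta$ it is uniform in $\Lambda$, and we call it a \emph{refresh}. Otherwise it follows another symmetric, finitely supported law. A refresh keeps the position fixed, and it randomizes all lamps in the current block.

Let $(b_n)$ be the positions of this walk. Let $\sigma_y$ be the index of the first refresh made in block $y$, and let $T$ be independent and distributed as in \eqref{eq:geom}.

\begin{lemma}\label{lem:ruin}
Suppose that the walk starts within $d\ge1$ blocks of $y$. Let $\tau_\rho$ be its exit time from the blocks in $[y-\rho,y+\rho]$, where $\rho\ge1$. Then, for $R\ge1$,
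\[
\PP(\tau_\rho<\sigma_y)\lesssim d/\rho,\qquad \PP(T<\sigma_y)\lesssim d/R .
\]
The expected number of visits to any given block before $\tau_\rho$ is $O(\rho)$.
\end{lemma}
\begin{proof}
The group $B$ acts on $\RR$ by isometries, with $z$ acting as translation by $1$. There is a point $o\in\RR$ equal to the $\mu$-average of the points $b_s\cdot o$. Indeed, every point has this property if there are no reflections, and otherwise the averaged map is a strict contraction. Put $\xi(b)=b\cdot o$, so that $\xi(z^xv)=x+O(1)$. Then $\xi(b_n)$ is a martingale, and its increments are bounded and have constant positive conditional variance.

The process $|\xi(b_n)-y|$ has no drift outside a bounded neighbourhood of $y$. By irreducibility, the expected time spent in that neighbourhood before $\sigma_y$ is $O(1)$. Hence $\EE|\xi(b_\tau)-y|\lesssim d$ for $\tau=\min\{\tau_\rho,\sigma_y\}$, which gives the first bound. For $d\le\rho$ it also gives
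\[
\EE\tau\lesssim\EE|\xi(b_\tau)-y|^2\lesssim\rho d .
\]
Taking $\rho=R$, and using $\PP(T<\tau)\le R^{-2}\EE\tau$, we get the second bound. Finally, for fixed $b$, the submartingale $|\xi(b_n)-\xi(b)|$ has a fixed positive drift at each visit to $b$. Optional stopping gives the last claim.
\end{proof}

\begin{proposition}\label{prp:W}
For $1\le r\le R$,
\[
\|W_r\cG_R\|_{\infty\to\infty}\lesssim rR^{-1},\qquad \|W_r\cG_R\|_{2\to2}\lesssim rR^{-3/2}.
\]
\end{proposition}
\begin{proof}
Let $u=\cG_Rf$ and $f'=u+R^2(1-Q)u$. Since $1-Q$ is $\Delta$ times a polynomial in $\Delta$, we have $\|f'\|_p\lesssim\|f\|_p$ by \eqref{eq:basic}. Apply \eqref{eq:geom} to the $Q$-walk, and integrate out the uniform increments. This gives
\begin{equation}\label{eq:FK}
u(\cdot,b)=\EE_b\big[\mathsf U_1\cdots\mathsf U_T\,f'(\cdot,b_T)\big],
\end{equation}
where each $\mathsf U_i$ is a right translation or an average in the lamp variable. The $\mathsf U_i$ are contractions and commute with every $E_J$. If step $i$ is a refresh in block $y$, then $\mathsf U_i=E_{\{y\}}\mathsf U_i$.

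\emph{The $\ell^\infty$ bound.} Let $b$ be in block $x$, and let $J=[x-ar,x+ar]$. By \eqref{eq:FK}, it suffices to show that
\begin{equation}\label{eq:cover}
\PP_b\Big(T<\max_{y\in J}\sigma_y\Big)\lesssim r/R .
\end{equation}
Let $y_\pm=x\pm(a+1)r$ and $\sigma=\max\{\sigma_{y_+},\sigma_{y_-}\}$. By Lemma \ref{lem:ruin}, $\PP(T<\sigma)\lesssim r/R$.

Fix $y\in J$. The walk has bounded steps, and it visits both $y_+$ and $y_-$ by time $\sigma$. So it enters a fixed bounded neighbourhood of $y$, and afterwards travels a distance $r-O(1)$, before time $\sigma$. By Lemma \ref{lem:ruin}, $\PP(\sigma<\sigma_y)\lesssim1/r$. At time $\sigma$ the walk is within $O(r)$ of $y$, and $T$ has no memory. Therefore
\[
\PP(\sigma\le T<\sigma_y)\lesssim\frac1r\cdot\frac rR=\frac1R .
\]
Summing over $y\in J$ gives \eqref{eq:cover}.

\emph{The $\ell^2$ bound.} Fix a large finite interval $J_0$. It suffices to estimate $W_ru$, uniformly in $J_0$, at those $x$ with $[x-ar,x+ar]\subset J_0$. The projections
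\[
\Pi_S=\prod_{y\in S}(1-E_{\{y\}})\prod_{y\in J_0\setminus S}E_{\{y\}}\qquad(S\subset J_0)
\]
act on the lamp variable and commute with $\Delta$ and $W_r$. They are mutually orthogonal and have sum $1$. So we may assume that $f=\Pi_Sf$.

At the positions considered, $W_ru$ then equals $u$ on the union $D$ of the blocks $x\in r\ZZ$ within distance $ar$ of $S$, and it vanishes elsewhere. Put $\sigma_S=\min_{y\in S}\sigma_y$. By \eqref{eq:FK},
\[
\|u(\cdot,b)\|_2\le\sum_{b'}k(b,b')\|f'(\cdot,b')\|_2,\qquad k(b,b')=\PP_b(b_T=b',\ T<\sigma_S).
\]
The kernel $k$ is symmetric. For $b\in D$, Lemma \ref{lem:ruin} gives $\sum_{b'}k(b,b')\lesssim r/R$.

Now start the walk in $D$, choose $y\in S$ within distance $ar$, and let $\rho$ be a large multiple of $r$. By the same lemma, $\sigma_y\le\tau_\rho$ with probability at least $1/2$, and the expected number of visits to $D$ before $\tau_\rho$ is $O(r)$. By the Markov property, the expected number of visits to $D$ before $\sigma_S$ is $O(r)$, from any starting point. As $\PP(T=n)\le R^{-2}$, we obtain $\sum_{b\in D}k(b,b')\lesssim r/R^2$. Schur's test concludes the proof.
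\end{proof}

\subsection{Martingale decomposition}
For a dyadic interval $I\subset\ZZ$, let $3I$ be the concentric interval of triple length. For $k\ge0$, define
\[
A_ku(x)=2^{-k}\sum_{x'\in I}E_{3I}u(x')\qquad(x\in I,\ |I|=2^k),\qquad D_k=A_k-A_{k+1}.
\]
Then $A_k$ is the conditional expectation for the partition of $G$ whose atoms are obtained by fixing $I$, $v$ and the lamps outside $3I$. These partitions become coarser as $k$ increases, and $A_k\to0$ strongly on $\ell^2$.

\begin{proposition}\label{prp:D}
Let $r=2^k$ and $R\ge1$. For $p\in\{2,\infty\}$,
\[
\|D_k\partial\,\cG_R\|_{p\to p}\lesssim R^{-1}\min\{r/R,R/r\}^{1/p}.
\]
\end{proposition}
\begin{proof}
Let $u=\cG_Rf$ with $\|f\|_p=1$. On $I=[y,y+r)$ we have
\begin{equation}\label{eq:tele}
A_k\partial u=r^{-1}E_{3I}\big(u(y+r)-u(y)\big).
\end{equation}

Suppose first that $r\ge R$. The case $p=\infty$ is clear from \eqref{eq:tele}. The case $p=2$ follows from \eqref{eq:tele} and the trace inequality
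\[
\sum_{y\in r\ZZ}\|u(y)\|_2^2\lesssim R^{-1}\|u\|_2^2+R\|\partial u\|_2^2\lesssim R^{-1}.
\]

Now let $r\le R$. Let $\hat I=[y_0,y_0+2r)$ be the parent of $I$, and put $w=E_{3\hat I}u$. On $I$,
\[
D_k\partial u=r^{-1}E_{3I}(1-E_{3\hat I})\big(u(y+r)-u(y)\big)\pm\frac1{2r}\sum_{i,j=0}^{r-1}\partial^2w(y_0+i+j).
\]
In the first term we may replace $u$ by $W_ru$, because $a\ge4$. By Proposition \ref{prp:W}, this term contributes
\[
O\big(r^{-1+1/p}\|W_ru\|_p\big)=O\big(r^{1/p}R^{-1-1/p}\big)
\]
to the $\ell^p$ norm.

For the second term, Lemma \ref{lem:base}(iii) gives
\[
\partial^2w=\kappa*E_{3\hat I}\Delta u+\kappa*E_{3\hat I}(\Delta_B-\Delta)u .
\]
By Lemma \ref{lem:base}(i), the function $E_{3\hat I}(\Delta_B-\Delta)u$ vanishes within distance $2r-a$ of $\hat I$. Hence, for some $c>0$ and all $x\in\hat I$,
\[
\|\partial^2w(x)\|_p\lesssim\sum_{x'}e^{-c|x-x'|}\big(\|\Delta u(x')\|_p+e^{-cr}\|(\Delta_B-\Delta)u(x')\|_p\big).
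\]
The second term therefore contributes at most a multiple of
\[
r\|\Delta u\|_p+re^{-cr}\|W_1u\|_p\lesssim rR^{-2}+re^{-cr}R^{-1-1/p}\lesssim R^{-1}(r/R)^{1/p}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wreath}(i)]
The nonamenable case was noted in the introduction. In the present case, fix $2<p<\infty$. By interpolation, Proposition \ref{prp:W} gives $\|W_1\cG_R\|_{p\to p}\lesssim R^{-1-1/p}$. Together with \eqref{eq:basic}, this shows that
\[
\sum_{j\ge0}\big(\|W_1\Theta_j\|_{p\to p}+\|\Delta\Theta_j\|_{p\to p}\big)<\infty .
\]
Also $\|(1-A_0)\partial u\|_p\lesssim\|W_1u\|_p$, and $A_0=\sum_{k\ge0}D_k$. By Lemmas \ref{lem:red}(i) and \ref{lem:base}(ii), it is enough to prove that the operators $U_m=\sum_kD_k\partial\,\Theta_{k+m}$ satisfy
\begin{equation}\label{eq:Um}
\|U_m\|_{p\to p}\lesssim2^{-|m|/p}(1+|m|)^{1/2}\qquad(m\in\ZZ).
\end{equation}

Write $d_k(f)=D_k\partial\,\Theta_{k+m}f$, and consider the sublinear operator
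\[
f^\sharp=\sup_n\Big(A_n\sum_{k\le n}|d_k(f)|^2\Big)^{1/2}.
\]
By Proposition \ref{prp:D} and Lemma \ref{lem:red}(ii),
\begin{equation}\label{eq:dk}
\sum_k\|d_k(f)\|_2^2\lesssim2^{-|m|}\|f\|_2^2,\qquad \|d_k(f)\|_\infty\lesssim\|f\|_\infty .
\end{equation}
By Doob's inequality, $f\mapsto f^\sharp$ is of weak type $(2,2)$, with constant $O(2^{-|m|/2})$. We claim that
\begin{equation}\label{eq:bmo}
\|f^\sharp\|_\infty^2\lesssim(1+|m|)\|f\|_\infty^2 .
\end{equation}
Marcinkiewicz interpolation and \eqref{eq:garsia} then yield \eqref{eq:Um}.

To prove \eqref{eq:bmo}, let $\|f\|_\infty=1$, and let $\cA$ be an atom of $A_n$ over the interval $I$. Let $\cA^*$ consist of the points with $x\in3I$ whose lamps outside $3I$ are those of $\cA$. Then $|\cA^*|\lesssim|\cA|$. Write $f=f_1+f_2$ with $f_1=f\chr_{\cA^*}$. By \eqref{eq:dk}, the mean over $\cA$ of $\sum_k|d_k(f_1)|^2$ is $O(1)$, and $|d_n(f_2)|\lesssim1$.

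For $k<n$, the values of $d_k(f_2)$ on $\cA$ involve $\Theta_{k+m}f_2$ only at points of $\cA^*$ within one block of $I$. To leave $\cA^*$ from such a point, the walk must cross at least $2^n-O(1)$ blocks. The operator $\cG_R\Psi_R=\cG_R^2-\cG_R^3$ involves walks of mean duration $O(R^2)$. By the maximal inequality for the martingale $\xi$, we have $|\cG_R\Psi_Rf_2|\lesssim R^24^{-n}$ at these points, for $R\ge1$. So \eqref{eq:tele} and \eqref{eq:dk} give
\[
|d_k(f_2)|\lesssim\min\{1,\,2^m4^{k+m-n}\}\quad\text{on }\cA .
\]
The squares of these bounds, for $k<n$, have sum $O(1+|m|)$. This proves \eqref{eq:bmo}.
\end{proof}

\section{An intermediate critical exponent}\label{s:inter}

Let $G=\cM\rtimes\ZZ^3$ and $\mu$ be as in Theorem \ref{thm:inter}. Write $\partial_i=\nabla_{(0,e_i)}$ and $\nabla_\circ=\nabla_{(1,0)}$. To a character $\chi$ of $\cM$ we associate the obstacle set
\[
S=\{x\in\ZZ^3:\chi(X^x)=-1\}.
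\]
On functions of the form $\chi(m)w(x)$, the operators $\nabla_\circ$ and $\Delta$ act on $w$ as
\[
-2\chr_S\qquad\text{and}\qquad H_S=\Delta_0+\tfrac27\chr_S,\qquad\text{where }\Delta_0=\tfrac17\sum_i\partial_i^*\partial_i .
\]
By Plancherel's theorem on $\cM$, bounds for such symbols on $\ell^2(\ZZ^3)$ that are uniform in $\chi$ give bounds on $\ell^2(G)$.

Let $Y_t$ be the continuous-time walk generated by $-\Delta_0$, killed at rate $2/7$ on $S$, and let $\sigma$ be its killing time. The symbol of $\cG_R$ is
\[
\cG_R^Sf(x)=\EE_x[f(Y_T);\,T<\sigma],
\]
where $T$ is now exponential with mean $R^2$. Let $N_r$ be the $r$-neighbourhood of $S$.

\subsection{Capacity of the obstacles}

\begin{lemma}\label{lem:fat}
There is $c_0>0$ such that $\PP_x(\sigma\le2r^2)\ge c_0$ for all $\chi$, all $r\ge1$ and all $x\in N_r$.
\end{lemma}
\begin{proof}
Put $e_0=0$. In characteristic two,
\[
(1+X_1+X_2+X_3)^{2^k}=1+X_1^{2^k}+X_2^{2^k}+X_3^{2^k}.
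\]
So every translate of $2^k\{e_0,e_1,e_2,e_3\}$ meets $S$ in an even number of points. Each $y\in S$ lies in four such translates. Hence we can select four distinct points of $S$ of the form $y+2^k(e_i-e_j)$ with $i\ne j$.

Take $y_n\in S$ with $|x-y_n|\le r$, where $2^n\le r<2^{n+1}$. For $k=n-1,\dots,0$, choose $y_k$ at random. It equals $y_{k+1}$ with probability $1/3$. It equals each of the four points selected for $y_{k+1}$ at scale $2^k$ with probability $1/6$. Thus $y_k\in y_n+2^k\ZZ^3$.

Each vector $e_i-e_j$ is nonzero modulo $2$, and the only other such vector congruent to it is its negative. So a given value of $y_k$ can be reached either only from itself, or from at most two other points. By induction, no value of $y_k$ has probability greater than $3^{k-n}$.

Since $|y_0-y_k|\lesssim2^k$, the law $\nu$ of $y_0$ gives mass $O(3^{k-n})$ to every ball of radius $2^k$. Consequently
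\[
\sup_{x'}\sum_y\frac{\nu(y)}{1+|x'-y|}\lesssim\sum_{k\le n}2^{-k}3^{k-n}\lesssim r^{-1}.
\]

For the walk without killing, let $\Xi=\int_0^{r^2}\nu(Y_t)\,dt$. The measure $\nu$ is carried by points of $S$ within distance $O(r)$ of $x$. The standard heat kernel and Green function bounds in $\ZZ^3$ \cite{LL10} give $\EE\Xi\gtrsim r^{-1}$ and $\EE\Xi^2\lesssim r^{-1}\EE\Xi$. Hence $\PP(\Xi>0)\gtrsim1$. Once on $S$, the walk is killed within unit time with probability bounded below.
\end{proof}

Let $\phi_k$, $k\ge0$, be Fourier multipliers on $\ZZ^3$ forming a smooth dyadic partition of unity, with $\phi_k$ supported at frequencies $\simeq2^{-k}$. They act on functions on $G$ through the variable $x$.

\begin{proposition}\label{prp:reg}
There is $\alpha\in(0,1]$ such that, on $\ell^2(G)$ and for $1\le2^k\le R$,
\[
\|\nabla_\circ\cG_R\|_{2\to2}\lesssim R^{-1-\alpha},\qquad \|\phi_k\partial_i\cG_R\|_{2\to2}\lesssim R^{-1}(2^k/R)^\alpha .
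\]
\end{proposition}
\begin{proof}
We first show that, for $r,R\ge1$,
\begin{equation}\label{eq:near}
\|\chr_{N_r}\cG_R^S\|_{2\to2}\lesssim(r/R)^{1+\alpha}.
\end{equation}
We may assume $r\le R$. By Lemma \ref{lem:fat}, the expected time spent in $N_r$ before $\sigma$ is $O(r^2)$. So the column sums of $\chr_{N_r}\cG_R^S$ are $O(r^2/R^2)$.

By the same lemma, if $C$ is large, then a walk started in $N_r$ is killed before travelling the distance $Cr$ with probability at least $c_0/2$. Apply this at the exit times from balls with geometrically increasing radii, centred at a nearest point of $S$. The probability of travelling the distance $\sqrt{rR}$ alive is then $O((r/R)^{2\alpha})$, for some $\alpha\in(0,1/2]$. The probability that $T$ occurs before this distance is travelled is $O(r/R)$. So the row sums are $O((r/R)^{2\alpha})$, and Schur's test gives \eqref{eq:near}. The case $r=1$ proves the first assertion.

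Now let $r=2^k$ and $w=\cG_R^Sf$. Choose $\eta:\ZZ^3\to[0,1]$ equal to $0$ on $S$ and to $1$ outside $N_{3r}$, with first differences $O(r^{-1})$ and second differences $O(r^{-2})$. Then
\[
\Delta_0(\eta w)=\eta H_Sw+h_0+\sum_i\partial_ih_i,\qquad r^2\|h_0\|_2+r\sum_i\|h_i\|_2\lesssim\|\chr_{N_{6r}}w\|_2 .
\]
Apply $\phi_k\Delta_0^{-1}$, and add $\phi_k((1-\eta)w)$. By \eqref{eq:near}, we obtain
\[
\|\phi_kw\|_2\lesssim\|\chr_{N_{6r}}w\|_2+r^2\|H_Sw\|_2\lesssim(r/R)^{1+\alpha}\|f\|_2 .
\]
On the range of $\phi_k$, the operator $\partial_i$ has norm $O(r^{-1})$. This proves the second assertion.
\end{proof}

\subsection{Proof of Theorem \ref{thm:inter}}

\begin{proof}[Proof that $p_*>2$]
Interpolate the first bound of Proposition \ref{prp:reg} with the trivial bound $\|\nabla_\circ\cG_R\|_{\infty\to\infty}\le2$. This shows that $\sum_j\|\nabla_\circ\Theta_j\|_{p\to p}<\infty$ for $p$ close to $2$.

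For the other derivatives, put $U_m=\sum_k\phi_k\partial_i\Theta_{k+m}$. We have $2^{-j}\Theta_j=\vartheta(4^j\Delta)$, where
\[
\vartheta(\lambda)=\int_1^2\frac{s^2\lambda}{(1+s^2\lambda)^3}\,ds .
\]
The functions $\sum_j\pm\vartheta(4^j\,\cdot)$ are holomorphic and uniformly bounded on $|\arg\lambda|<3\pi/4$. By Cowling's multiplier theorem for symmetric contraction semigroups \cite{C83} and Khintchine's inequality, for $1<p<\infty$,
\[
\Big\|\Big(\sum_j|2^{-j}\Theta_jf|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p .
\]
Littlewood--Paley theory on each coset of $\ZZ^3$ gives
\[
\Big\|\Big(\sum_k|(2^k\phi_k\partial_i)^*g|^2\Big)^{1/2}\Big\|_q\lesssim\|g\|_q .
\]
By duality, $\|U_m\|_{p\to p}\lesssim2^m$ for all $m\in\ZZ$ and $1<p<\infty$.

For $m\ge0$, Proposition \ref{prp:reg} and Lemma \ref{lem:red}(ii) also give $\|U_m\|_{2\to2}\lesssim2^{-\alpha m}$. Interpolating between $\ell^2$ and $\ell^4$, we see that $\sum_m\|U_m\|_{p\to p}<\infty$ for $p>2$ close to $2$. Lemma \ref{lem:red}(i) now applies.
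\end{proof}

\begin{proof}[Proof that $p_*\le6$]
Map $\cM$ to $\FF_2[[X_1,X_2]][X_1^{-1},X_2^{-1}]$ by $X_3\mapsto1+X_1+X_2$. Let $\chi(m)=-1$ exactly when the image of $m$ has constant term $1$. The corresponding set $S$ contains the $x_3$-axis, and it is contained in the wedge $\{x_1\le0,\ x_2\le0\}$.

Fix $\gamma\in(2/3,1)$. We claim that there is $x^0\in\ZZ^2$ such that
\begin{equation}\label{eq:survive}
\PP_{(x^0,x_3)}(T<\sigma)\gtrsim R^{-\gamma}\qquad\text{for all $x_3$ and all large $R$}.
\end{equation}
Use polar coordinates $(\rho,\theta)$ in the $(x_1,x_2)$-plane, with $\theta=0$ in the direction $(1,1)$. The wedge is then $|\theta|\ge3\pi/4$. For small $\varepsilon>0$, the function
\[
h=\rho^\gamma(\cos\gamma\theta+\varepsilon)
\]
is positive exactly on a sector $|\theta|<\theta_0$ with $\theta_0<3\pi/4$. Its Euclidean Laplacian is $\varepsilon\gamma^2\rho^{\gamma-2}$. Its discrete Laplacian differs from this by $O(\rho^{\gamma-4})$ on the sector. So, for large $C$, the function $h_1=\max\{h-C,0\}$ is subharmonic on $\ZZ^2$.

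Take $x^0$ with $h_1(x^0)>0$. By optional stopping, the walk from $x^0$ reaches $\rho\ge R$ without leaving $\{h_1>0\}$ with probability $\gtrsim R^{-\gamma}$. It is then at distance $\gtrsim R$ from the wedge. So $T$ occurs before it reaches the wedge with conditional probability $\gtrsim1$. This proves \eqref{eq:survive}.

Now assume $(R_p)$. Let $w$ be finitely supported on $\ZZ^3$. Let $\cM_0$ be the additive subgroup of $\cM$ generated by the $X^x$ with $x\in\operatorname{supp}w$, which is finite. Applying \eqref{eq:moment} to $\chi(m)\chr_{\cM_0}(m)w(x)$, we get
\[
\|\chr_Sw\|_p+\sum_i\|\partial_iw\|_p\lesssim R^{-1}\|w\|_p+R\|H_Sw\|_p .
\]
By density, this holds for all $w\in\ell^p(\ZZ^3)$. The left-hand side controls $\|w(x^0,\cdot)\|_{\ell^p(\ZZ)}$, because $S$ contains the $x_3$-axis.

Let $\delta>0$, and take $w=\cG_R^Sf$ with $f=\chr_{\{|x|\le2R^{1+\delta}\}}$. The right-hand side is then $O(R^{-1+3(1+\delta)/p})$. The probability that the walk travels the distance $R^{1+\delta}/2$ by time $T$ decays faster than any power of $R$. So \eqref{eq:survive} gives $w(x^0,x_3)\gtrsim R^{-\gamma}$ for $|x_3|\le R^{1+\delta}$. Hence
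\[
R^{-\gamma+(1+\delta)/p}\lesssim R^{-1+3(1+\delta)/p}
\]
for large $R$, that is, $1-\gamma\le2(1+\delta)/p$. Letting $\gamma\to2/3$ and $\delta\to0$, we conclude that $p\le6$.
\end{proof}

\end{document}
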